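\documentclass[12pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\divv}{div}

\title[Unique continuation for Osgood coefficients]{A short proof of elliptic unique continuation for Osgood coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Jeznach's bound on the vanishing order of solutions of $-\divv(A\nabla u)=0$, where the modulus of continuity of $A$ satisfies the Osgood condition and certain auxiliary hypotheses. The proof integrates one differential inequality for a solid frequency function. This inequality passes from smooth to rough coefficients by continuity in $W^{1,2}$. A brief further argument shows that the Osgood condition alone is enough.
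\end{abstract}

\maketitle

\section{Introduction}

How fast can a nonzero solution of an elliptic equation decay at a point? We consider this question for
\begin{equation}\label{eqn:soln}
-\divv(A\nabla u)=0 \quad\text{in } B_1\subset\R^n,
\end{equation}
with $A$ symmetric and uniformly elliptic. The \textit{vanishing order} of $u$ at $0$ is the supremum of those $N\ge0$ for which $r^{-2N}\fint_{B_r}u^2\to0$ as $r\to0$. The equation has the \textit{strong unique continuation property} if nonzero solutions have finite vanishing order at every point, and the \textit{weak} one if they cannot vanish on an open set.

Strong unique continuation for Lipschitz $A$ goes back to \cite{AKS62}. Garofalo and Lin \cite{GL86} gave a proof based on the almost-monotonicity of Almgren's frequency, which in the normalization of \cite{Jez25} is
\begin{equation}\label{eqn:almgren}
N_u^A(r)=\frac{r\int_{B_r}\ip{A\nabla u}{\nabla u}}{\int_{\partial B_r}\mu u^2},
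\qquad \mu(x)=\frac{\ip{A(x)x}{x}}{\abs{x}^2}.
\end{equation}
For $n\ge3$, the examples of Pli\'s \cite{Pli63} and Miller \cite{Mil74} show that H\"older continuity does not suffice. Mandache \cite{Man98} showed that weak unique continuation can fail for every modulus of continuity $\omega$ with $\int_0^1dt/\omega(t)<\infty$. On the positive side, Tarama \cite{Tar97} obtained local uniqueness in the Cauchy problem for a class of non-Lipschitz coefficients by Carleman estimates, and Liu \cite{Liu26} recently proved strong unique continuation for scalar coefficients in $C^{0,1/2}$.

The purpose of this note is to give a short proof of the following result of Jeznach \cite[Theorem 1.1]{Jez25}, which covers log-Lipschitz matrices.

\begin{thm}\label{thm:main}
Let $u\in W^{1,2}(B_1)$ be a nonzero solution of \eqref{eqn:soln}. Suppose that $A$ is symmetric and uniformly elliptic with constant $\lambda$, that $A(0)=I$, and that $A$ has modulus of continuity $\omega$. Put $\phi(t)=\omega(t)/t$ and assume:
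\begin{enumerate}
\item $\int_0^1\omega(t)^{-1}\,dt=\infty$ (the Osgood condition);\label{cond:osgood}
\item for some $C_1>1$ and some $g\in L^1((0,1);\R_+)$, we have $\phi(st)\le C_1\phi(s)g(t)$ whenever $0<s,t\le C_1^{-1}$.\label{cond:g}
\end{enumerate}
Then there is $N$, depending only on $n$, $\lambda$, $\omega$ and $N_u^A(1)$, such that
\begin{equation}\label{eqn:doubling}
\int_{B_R}u^2\le 2\lambda^{-2}\Big(\frac Rr\Big)^{2N}\int_{B_r}u^2,\qquad 0<r\le R\le1.
\end{equation}
In particular, the vanishing order of $u$ at $0$ is at most $N$.
\end{thm}

The statement in \cite{Jez25} also requires $g$ to be doubling, which we do not need. With a separate argument, the method removes $g$ altogether.

\begin{thm}\label{thm:osgood}
Theorem \ref{thm:main} remains true without hypothesis \eqref{cond:g}.
\end{thm}

To our knowledge Theorem \ref{thm:osgood} is new. It can be applied at any point after an affine change of variables. In view of \cite{Man98}, the Osgood condition is therefore exactly the condition on $\omega$ that guarantees strong unique continuation when $n\ge3$.

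\subsection{Discussion of the proof and of earlier work}

In \cite{Jez25}, $A$ is mollified at scale $r/N$, where $N=N_u^A(r)$, and $u$ is compared with a solution of the mollified equation on every sphere between the radii $r(1-1/N)$ and $r$. This controls the frequency over one finite step. The steps are chained by applying a discrete Osgood lemma to a running supremum of the frequency. A second approximation argument then converts the frequency bound into doubling.

We take three ideas from that paper: mollification at a scale set by the frequency, the comparison solution, and the use of Osgood's integral. The comparison on inner spheres, the stepping, the discrete lemma and the second approximation all become unnecessary, for two reasons.

First, we use a frequency $K=1+D/H$ built from integrals over balls. Its derivative involves no boundary values of $\nabla u$, and $H,H',D,D'$ are all bounded quadratic forms on $W^{1,2}$. An inequality among these four numbers therefore passes from smooth to rough coefficients, at a single radius, by the energy estimate alone.

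Second, although this crude transfer loses powers of $K$, the loss is harmless. We mollify at scale $r/K^4$ instead of $r/K$, and the divergence of $\int dt/(t\phi(t))$ is unaffected when $\phi(t)$ is replaced by $\phi(t^4)$. The outcome is the pointwise inequality
\[
K'(r)\ge-CK(r)\,\phi\big(r/K(r)^4\big),
\]
and Theorem \ref{thm:main} follows by separating variables.

The solid frequency is due to Kukavica \cite{Kuk00}; see also \cite{Zhu16}. Its almost-monotonicity for smooth coefficients (Lemma \ref{lem:smooth}) is an adaptation of \cite{GL86}, and versions of it appear in \cite{BG16,Dav25}. We include the proof. The device of arguing only at radii where a frequency has nonpositive derivative also occurs in \cite{Neu26}. For Theorem \ref{thm:osgood} we use, in addition, the known principle that a nearly harmonic function cannot increase its frequency past a non-integer degree as the scale shrinks; compare \cite{LS22,HJ23,JW26}.

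\subsection{Conventions and organization}

We work in dimension $n\ge2$. Ellipticity with constant $\lambda\in(0,1)$ means $\lambda I\le A\le\lambda^{-1}I$. A modulus of continuity is a continuous, nondecreasing, concave function $\omega$ on $[0,1]$ that vanishes only at $0$; thus $\phi$ is nonincreasing. The matrix $A$ has modulus $\omega$ if $\abs{A(x)-A(y)}\le\omega(\abs{x-y})$ whenever $\abs{x-y}\le1$. Unless stated otherwise, $C$ and the constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $n$ and $\lambda$. We write $\norm{\cdot}$ for the norm of $W^{1,2}(B_1)$. By \textit{the data} we mean $n$, $\lambda$, $\omega$ and $N_u^A(1)$. Note that the denominator of $N_u^A(1)$ is positive, since a solution with zero trace vanishes.

Section \ref{sec:freq} proves Theorem \ref{thm:main}, using two routine estimates that are proved in the Appendix. Section \ref{sec:osgood} is needed only for Theorem \ref{thm:osgood}.

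\section{Frequency bounds}\label{sec:freq}

Let $u$ and $A$ be as in Theorem \ref{thm:main}. We attach two functions to the modulus $\omega$:
\[
\Psi(t)=\int_t^1\frac{ds}{\omega(s)},\qquad G(t)=\sup_{0<s\le1}\frac{\phi(st)}{\phi(s)},\qquad 0<t\le1.
\]
Both are nonincreasing, and $G(t)\le1/t$ because $\omega$ is nondecreasing. Hypothesis \eqref{cond:osgood} says that $\Psi(t)\to\infty$ as $t\to0$. Hypothesis \eqref{cond:g} is used only to ensure that $G\in L^1(0,1)$. Indeed, for $s\le1$ and $t\le C_1^{-1}$ it gives
\[
\phi(st)\le\phi(st/C_1)\le C_1\phi(s/C_1)g(t)\le C_1^2\phi(s)g(t).
\]

\begin{defn}\label{defn:freq}
With $\mu$ as in \eqref{eqn:almgren} and $0<r\le1$, let
\[
H(r)=\int_{B_r}\mu u^2,\qquad D(r)=\int_{B_r}(r^2-\abs{x}^2)\ip{A\nabla u}{\nabla u}.
\]
Let $r_*=\inf\{r:H(r)>0\}<1$. The \textit{solid frequency} of $u$ is
\[
K(r)=1+\frac{D(r)}{H(r)},\qquad r_*<r\le1.
\]
The corresponding quantities for another pair $(\bar A,v)$ are written $\bar\mu,\bar H,\bar D$.
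\end{defn}

The trace of $u$ on $\partial B_r$ depends continuously on $r$ in $L^2$. Hence $H,D\in C^1((0,1])$, with
\[
H'(r)=\int_{\partial B_r}\mu u^2,\qquad D'(r)=2r\int_{B_r}\ip{A\nabla u}{\nabla u}.
\]
We begin with the trace inequality, in a form that will be used three times.

\begin{lemma}\label{lem:trace}
Let $C_0=(n+1)\lambda^{-4}$. For all $M\ge1$ and $0<r\le1$,
\[
rH'(r)\le C_0MH(r)+\frac{rD'(r)}{2M}.
\]
\end{lemma}

\begin{proof}
By the divergence theorem and Young's inequality,
\[
r\int_{\partial B_r}u^2=\int_{B_r}\big(nu^2+2u\ip{x}{\nabla u}\big)
\le\Big(n+\frac{M}{\lambda^2}\Big)\int_{B_r}u^2+\frac{\lambda^2r^2}{M}\int_{B_r}\abs{\nabla u}^2.
\]
Now use $\lambda\le\mu\le\lambda^{-1}$ and $A\ge\lambda I$.
\end{proof}

Next comes almost-monotonicity for smooth coefficients.

\begin{lemma}\label{lem:smooth}
Let $\bar A$ be smooth, symmetric and elliptic with constant $\lambda$, and suppose that $\abs{\bar A-I}+\abs{\nabla\bar A}\le L$ in $B_1$. If $v\in W^{1,2}(B_1)$ solves $\divv(\bar A\nabla v)=0$, then
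\[
\bar D'\bar H-\bar D\bar H'\ge-CL\,\bar D\bar H\qquad\text{at } r=1.
\]
\end{lemma}

\begin{proof}
Put $\beta=\bar Ax/\bar\mu$. Then $\beta(x)=F(x,\bar A(x))$, where $F(x,P)=\abs{x}^2Px/\ip{Px}{x}$ is smooth for $x\ne0$, homogeneous of degree one in $x$, and satisfies $F(x,I)=x$. Therefore $\abs{\partial_xF-I}\lesssim\abs{P-I}$ and $\abs{\partial_PF}\lesssim\abs{x}$ when $\lambda I\le P\le\lambda^{-1}I$. So $\beta$ is Lipschitz, and we have
\[
\nabla\beta=I+O(L),\qquad \ip{\beta}{x}=\abs{x}^2,\qquad \divv(\bar Ax)=n\bar\mu+O(L).
\]

Fix $r<1$, so that $v$ is smooth on $\overline{B_r}$. Write
\[
w=r^2-\abs{x}^2,\qquad e=\ip{\bar A\nabla v}{\nabla v},\qquad V=\ip{\bar Ax}{\nabla v}.
\]
Testing the equation with $wv$ gives $\bar D=2\int_{B_r}vV$. Consequently
\begin{equation}\label{eqn:H}
r\bar H'=\int_{B_r}\divv(v^2\bar Ax)=(n+O(L))\bar H+\bar D.
\end{equation}
For a Lipschitz vector field $X$, the product rule and the equation give the Rellich identity
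\[
\divv\big(eX-2\ip{X}{\nabla v}\bar A\nabla v\big)
=e\divv X+\ip{(\partial_X\bar A)\nabla v}{\nabla v}-2\ip{(\nabla X)\bar A\nabla v}{\nabla v}.
\]
Take $X=w\beta$, for which $\nabla X=w\nabla\beta-2\beta\otimes x$. The right side becomes
\[
(n-2+O(L))we-2\abs{x}^2e+4V^2/\bar\mu=(n+O(L))we-2r^2e+4V^2/\bar\mu.
\]
Its integral over $B_r$ is zero because $X=0$ on $\partial B_r$. That is,
\begin{equation}\label{eqn:D}
r\bar D'=(n+O(L))\bar D+4\int_{B_r}V^2/\bar\mu.
\end{equation}
By Cauchy--Schwarz, $\bar D^2\le4\bar H\int_{B_r}V^2/\bar\mu$. So \eqref{eqn:H} and \eqref{eqn:D} give $r(\bar D'\bar H-\bar D\bar H')\ge-CL\bar D\bar H$. Let $r\to1$.
\end{proof}

The four numbers in Lemma \ref{lem:smooth} are stable under a uniform change of the coefficients.

\begin{lemma}\label{lem:compare}
Let $\bar A$ be continuous on $\overline{B_1}$, symmetric and elliptic with constant $\lambda$, and suppose that $\abs{A-\bar A}\le\delta$. Let $v$ solve $\divv(\bar A\nabla v)=0$ with $v-u\in W^{1,2}_0(B_1)$. If $Q$ is any of $H(1),H'(1),D(1),D'(1)$, then
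\[
\abs{Q}+\abs{\bar Q}\lesssim\norm{u}^2,\qquad \abs{Q-\bar Q}\lesssim\delta\norm{u}^2.
\]
\end{lemma}

\begin{proof}
We may assume $\delta\le2/\lambda$. Each $Q$ is a quadratic form in $u$ that is linear in $A$ and bounded by $C\sup\abs{A}\,\norm{u}^2$; for $H'(1)$ this is the trace theorem. The claim follows because $\norm{u-v}\lesssim\delta\norm{u}$ by Lemma \ref{lem:energy}.
\end{proof}

We can now prove the key inequality. It holds for every modulus of continuity.

\begin{lemma}\label{lem:key}
For $r_*<r\le1$ we have $K'(r)\ge-CK(r)\,\phi\big(r/K(r)^4\big)$.
\end{lemma}

\begin{proof}
Replacing $u,A$ by $u(r\,\cdot),A(r\,\cdot)$ replaces $K$ by $K(r\,\cdot)$ and $\phi$ by $r\phi(r\,\cdot)$. So it suffices to treat $r=1$, and all quantities below are evaluated there. Normalize $H=1$. Then $D=K-1$ and $K'=D'-DH'$.

We may assume $K'\le0$, and so $D'\le KH'$. Lemma \ref{lem:trace} with $M=K$ then gives $H'\le C_0K+H'/2$. Thus $H'\lesssim K$ and $D'\lesssim K^2$, whence
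\begin{equation}\label{eqn:crude}
\norm{u}^2\lesssim K^2,\qquad K'\ge-CK^2.
\end{equation}
Put $L=\phi(K^{-4})$. If $L\ge K$, the second estimate in \eqref{eqn:crude} finishes the proof. Suppose then that $L<K$.

Let $\bar A$ be the mollification of $A$ at scale $K^{-4}$ given by Lemma \ref{lem:mollify}. It satisfies
\[
\abs{A-\bar A}\le\delta:=LK^{-4},\qquad \abs{\bar A-I}+\abs{\nabla\bar A}\lesssim L.
\]
Let $v$ be as in Lemma \ref{lem:compare}. By that lemma and \eqref{eqn:crude}, a product of two of the numbers $\bar H,\bar H',\bar D,\bar D'$ changes by $O(\delta K^4)=O(L)$ when the bars are removed. Hence Lemma \ref{lem:smooth} yields
\[
K'=D'H-DH'\ge-CL\,DH-C(1+L)L.
\]
Since $DH\le K$ and $1+L\le2K$, this gives $K'\ge-CLK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Step 1: the initial value.} Let $N_1=N_u^A(1)$, so that $D'(1)=2N_1H'(1)$. Lemma \ref{lem:trace} with $M=1+2N_1$ gives $H'(1)\le2C_0(1+2N_1)H(1)$. Since $D(1)\le D'(1)/2=N_1H'(1)$, we obtain
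\begin{equation}\label{eqn:start}
K(1)\le1+2C_0N_1(1+2N_1).
\end{equation}

\textit{Step 2: the frequency bound.} Set $y=K^{-4}\in(0,1]$. By Lemma \ref{lem:key},
\begin{equation}\label{eqn:ode}
y'\le Cy\,\phi(ry)\le CG(r)\,\omega(y).
\end{equation}
Dividing by $\omega(y)$ and integrating, we find
\begin{equation}\label{eqn:integrated}
\Psi(y(r))\le\Psi(y(1))+C\int_r^1G(t)\,dt,\qquad r_*<r\le1.
\end{equation}
As $G\in L^1(0,1)$ and $\Psi(t)\to\infty$ when $t\to0$, this bounds $y$ from below. So $K\le M$ on $(r_*,1]$, where by \eqref{eqn:start} the constant $M$ depends only on the data.

\textit{Step 3: doubling.} Given that $K\le M$ on $(r_*,1]$, put $\tilde H=H-D/(2M)$. Then $H/2\le\tilde H\le H$ there, and Lemma \ref{lem:trace} gives $r\tilde H'\le C_0MH\le2C_0M\tilde H$. Therefore
\[
H(R)\le2(R/r)^{2C_0M}H(r),\qquad r_*<r\le R\le1.
\]
If $r_*$ were positive, we would have $H(r_*)=0$, and letting $r\downarrow r_*$ would give $H(1)=0$. Hence $r_*=0$, and \eqref{eqn:doubling} holds with $N=C_0M$.
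\end{proof}

\begin{rmk}
Bounds on spheres, like those in \cite{Jez25}, follow from \eqref{eqn:doubling} by standard estimates. Let $r\le1/2$ and $m=(\fint_{B_r}u^2)^{1/2}$, and allow constants to depend on $N$. By \eqref{eqn:doubling} and the De Giorgi--Nash and Caccioppoli estimates, for some $\alpha=\alpha(n,\lambda)>0$,
\[
\sup_{B_r}\abs{u}+r^\alpha[u]_{C^\alpha(B_r)}\lesssim m,\qquad r^2\fint_{B_r}\abs{\nabla u}^2\lesssim m^2.
\]
By the maximum principle, $\abs{u}\ge m$ at some point of $\partial B_r$. Hence $\abs{u}\ge m/2$ on a spherical cap of radius comparable to $r$, and $\fint_{\partial B_r}u^2$ is comparable to $m^2$. So the spherical averages are doubling and $N_u^A(r)\lesssim1$ for $r\le1/2$.
\end{rmk}

\section{General Osgood moduli}\label{sec:osgood}

We now drop hypothesis \eqref{cond:g}. Since $G(t)\le1/t$, estimates \eqref{eqn:start} and \eqref{eqn:integrated} still bound $K(r)$ in terms of the data and a lower bound for $r$. In particular, if $r_*$ were positive then $K$ would be bounded on $(r_*,1]$, which Step 3 excludes. So $r_*=0$, and it remains to bound $K$ near the origin. The first observation is that even integers act as barriers for $K$ at small scales.

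\begin{lemma}\label{lem:barrier}
There is $c_0=c_0(n,\lambda)>0$ such that $K'(r)>0$ whenever $K(r)$ is an even integer and $\omega(r)K(r)^4\le c_0$.
\end{lemma}

\begin{proof}
Put $\delta=\omega(r)$. Rescale and normalize as in Lemma \ref{lem:key}, so that $r=1$, $H=1$ and $\abs{A-I}\le\delta$. Then $m=D=K-1$ is odd. Suppose that $K'\le0$, so that \eqref{eqn:crude} holds.

Take $\bar A=I$ in Lemma \ref{lem:compare}. Expand $v=\sum_kv_k$ in homogeneous harmonic polynomials of degree $k$, and let $a_k=\int_{B_1}v_k^2$. By orthogonality and the identity $\bar D(s)=2\int_{B_s}v\ip{x}{\nabla v}$,
\[
\bar H(s)=\sum_ka_ks^{2k+n},\qquad \bar D(s)=\sum_k2k\,a_ks^{2k+n}.
\]
Since $m$ is odd, it follows that at $s=1$
\[
\bar D'-m\bar H'-(n+m)(\bar D-m\bar H)=\sum_k(2k-m)^2a_k\ge\bar H.
\]
Without the bars, the left side equals $K'$ and the right side equals $1$. By Lemma \ref{lem:compare} and \eqref{eqn:crude}, removing the bars costs $O(\delta K^4)$. So $K'\ge1-Cc_0$, which is a contradiction if $c_0$ is small.
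\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osgood}]
Put
\[
\epsilon(r)=rK(r)^{-4},\qquad \eta(r)=3^4c_0^{-1}r\,\omega(r)=3^4c_0^{-1}r^2\phi(r).
\]
Fix $r_0\in(0,1)$, depending only on $\omega$ and $c_0$, such that $\eta(r)\le r$ for $r\le r_0$. We first show that $\epsilon\ge\eta$ at some radius that is not too small.

Suppose that $\epsilon<\eta$ on $[\rho,r_0]$, and let
\[
J=\int_\rho^{r_0}\frac{dr}{r\,\phi(\eta(r))}.
\]
The first inequality in \eqref{eqn:ode} gives $\epsilon'\le\epsilon/r+C\omega(\epsilon)$. Since $\phi(\epsilon)\ge\phi(\eta)$, we get $\epsilon'/\omega(\epsilon)\le1/(r\phi(\eta))+C$, and hence
\begin{equation}\label{eqn:upper}
\Psi(\eta(\rho))\le\Psi(\epsilon(\rho))\le\Psi(\epsilon(r_0))+J+C.
\end{equation}
On the other hand, $\phi$ is Lipschitz on $[\rho,r_0]$ by the concavity of $\omega$. Using $\phi'\le0$ and $\phi(\eta(r))\ge\phi(r)$, we have almost everywhere
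\[
\frac{\eta'}{\omega(\eta)}=\frac1{\phi(\eta)}\Big(\frac2r+\frac{\phi'(r)}{\phi(r)}\Big)
\ge\frac2{r\phi(\eta)}+\frac{\phi'(r)}{\phi(r)^2}.
\]
Integration gives $\Psi(\eta(\rho))\ge2J-1/\phi(1)$. Combining this with \eqref{eqn:upper},
\[
\Psi(\eta(\rho))\le2\Psi(\epsilon(r_0))+1/\phi(1)+2C.
\]
The right side is bounded in terms of the data, while the left side tends to infinity as $\rho\to0$. So there is $\rho_0>0$, depending only on the data, such that $\epsilon(r_1)\ge\eta(r_1)$ for some $r_1\in[\rho_0,r_0]$. In other words, $\omega(r_1)(3K(r_1))^4\le c_0$.

Let $\ell$ be the even integer in $(K(r_1),K(r_1)+2]$. Then $\ell\le3K(r_1)$, so $\omega(r)\ell^4\le c_0$ for all $r\le r_1$. If $K$ took the value $\ell$ in $(0,r_1)$, then $K'\le0$ at the largest such radius, contradicting Lemma \ref{lem:barrier}. Thus $K<K(r_1)+2$ on $(0,r_1]$. Since $K$ is bounded on $[\rho_0,1]$ in terms of the data, the same is true on $(0,1]$. Step 3 of the proof of Theorem \ref{thm:main} now gives \eqref{eqn:doubling}.
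\end{proof}

\section{Appendix}

For completeness we prove the two standard estimates used in Section \ref{sec:freq}. Here $A$ and $u$ are as in Theorem \ref{thm:main}, and $\omega$ is any modulus of continuity.

\begin{lemma}\label{lem:mollify}
For each $\epsilon\in(0,1]$ there is a smooth symmetric matrix $\bar A$ on $\R^n$, elliptic with constant $\lambda$, such that $\abs{A-\bar A}\le\omega(\epsilon)$ and $\abs{\bar A-I}+\abs{\nabla\bar A}\lesssim\phi(\epsilon)$ in $B_1$.
\end{lemma}

\begin{proof}
Extend $A$ to $\overline{B_1}$ by continuity, and then to $\R^n$ by composing with the nearest-point projection onto $\overline{B_1}$. This preserves $\lambda$ and $\omega$. Let $\bar A=A*\zeta_\epsilon$, where $\zeta_\epsilon$ is a standard nonnegative mollifier supported in $B_\epsilon$. Then $\abs{A-\bar A}\le\omega(\epsilon)$. Since $\int\nabla\zeta_\epsilon=0$, we also have $\abs{\nabla\bar A}\lesssim\omega(\epsilon)/\epsilon$. Finally, $A(0)=I$ gives $\abs{\bar A-I}\le\omega(\epsilon)+\omega(1)\le2\phi(\epsilon)$ in $B_1$.
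\end{proof}

\begin{lemma}\label{lem:energy}
If $\bar A$, $\delta$ and $v$ are as in Lemma \ref{lem:compare}, then $\norm{u-v}\lesssim\delta\norm{u}$.
\end{lemma}

\begin{proof}
Testing both equations with $z=u-v\in W_0^{1,2}(B_1)$ gives
\[
\int_{B_1}\ip{\bar A\nabla z}{\nabla z}=\int_{B_1}\ip{(\bar A-A)\nabla u}{\nabla z}.
\]
Now apply ellipticity, Cauchy--Schwarz and the Poincar\'e inequality.
\end{proof}

\end{document}
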